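\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\uu}{\boldsymbol{u}}
\newcommand{\vv}{\boldsymbol{v}}
\newcommand{\ww}{\boldsymbol{w}}
\newcommand{\WW}{\boldsymbol{W}}
\newcommand{\BB}{\boldsymbol{B}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\cc}{\boldsymbol{c}}
\newcommand{\ee}{\boldsymbol{e}}
\newcommand{\ff}{\boldsymbol{f}}
\newcommand{\hh}{\boldsymbol{h}}
\newcommand{\nn}{\boldsymbol{n}}
\newcommand{\EE}{\boldsymbol{E}}
\newcommand{\GG}{\boldsymbol{G}}
\newcommand{\HH}{\boldsymbol{H}}
\newcommand{\LL}{\boldsymbol{L}}
\newcommand{\MM}{\boldsymbol{M}}
\newcommand{\XX}{\boldsymbol{X}}
\newcommand{\YY}{\boldsymbol{Y}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bXi}{\boldsymbol{\Xi}}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
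\newcommand{\cT}{\mathcal{T}}
\newcommand{\pd}{\partial}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\Grad}{\nabla}
\newcommand{\Div}{\nabla \cdot}
\newcommand{\Curl}{\nabla \times}
\newcommand{\Laplace}{\Delta}
\newcommand{\norm}[1]{\| #1 \|}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Non-uniqueness for a coupled parabolic-elliptic model]{Non-uniqueness for a coupled parabolic-elliptic model of magnetic relaxation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Magnetic relaxation, coupled parabolic-elliptic problem, Leray--Hopf solutions, non-uniqueness, resistive instability.}
\subjclass[2020]{Primary: 35A02, 35Q35, 76W05. Secondary: 35M31, 76E25.}

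\begin{document}

\begin{abstract}
We show that weak solutions of resistive magnetohydrodynamics without fluid inertia, which McCormick, Robinson and Rodrigo proved to be unique in two dimensions, are not unique in three. For every $s<1/2$, each field in a dense subset of $H^{s}_{\sigma}(\R^{3})$ is the initial value of a continuum of solutions of the unforced equations that satisfy the energy equality; at $s=1/2$ local uniqueness holds. The velocity of each of these solutions satisfies
\[
\int_{0}^{T}\big(\norm{\uu}_{L^{\infty}}^{2}+\norm{\Grad\uu}_{L^{\infty}}\big)\,\rd t<\infty,
\]
which for the Navier--Stokes equations would imply uniqueness. The proof rests on a resistive instability of nested spherical magnetic shells.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns uniqueness for the following system for a velocity $\uu$, a magnetic field $\BB$ and a total pressure $p$ on $\R^{3}$, with viscosity $\nu>0$ and resistivity $\eta>0$:
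\begin{subequations}
\label{eqn:SM}
\begin{align}
-\nu\Laplace\uu+\Grad p&=(\BB\cdot\Grad)\BB,\\
\pd_{t}\BB+(\uu\cdot\Grad)\BB-\eta\Laplace\BB&=(\BB\cdot\Grad)\uu,\\
\Div\uu=\Div\BB&=0.
\end{align}
\end{subequations}
These are the equations of magnetohydrodynamics (MHD) for a fluid without inertia. McCormick, Robinson and Rodrigo~\cite{MRR} studied them as a step towards Moffatt's method of magnetic relaxation~\cite{Moffatt}. They proved that in two dimensions every initial field in $L^{2}$ gives rise to a unique global weak solution, and the published version of their paper also constructs global weak solutions in three dimensions. To our knowledge, the uniqueness of the latter has remained open.

As observed in \cite{MRR}, the system resembles the vorticity form of the Navier--Stokes equations. In three dimensions the two also have the same critical Sobolev exponent, $1/2$. By a \emph{Leray--Hopf solution} on $[0,T]$ we mean a distributional solution with $\uu\in L^{2}(0,T;\dot H^{1})$ and $\BB\in C_{w}([0,T];L^{2})\cap L^{2}(0,T;H^{1})$ such that $\BB(0)=\BB_{0}$ and, for all $t$,
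\begin{equation}
\label{eqn:Energy}
\norm{\BB(t)}_{L^{2}}^{2}+2\int_{0}^{t}\big(\nu\norm{\Grad\uu}_{L^{2}}^{2}+\eta\norm{\Grad\BB}_{L^{2}}^{2}\big)\,\rd\tau\leq\norm{\BB_{0}}_{L^{2}}^{2}.
\end{equation}
Write $H^{s}_{\sigma}$ for the divergence-free fields in $H^{s}(\R^{3})$. Our main result identifies the values of $s$ for which such solutions are locally unique.

\begin{theorem}
\label{thm:Main}
Let $\nu,\eta>0$ and $0\leq s<1/2$. There is a dense subset of $H^{s}_{\sigma}$, containing compactly supported fields of arbitrarily small norm, each element $\BB_{0}$ of which is the initial value of a family $(\uu^{a},\BB^{a})_{a\in\R}$ of Leray--Hopf solutions of \eqref{eqn:SM}, on intervals $[0,T_{a}]$, such that:
\begin{itemize}
\item[$\bullet$] no two of them agree on any interval $(0,T)$;
\item[$\bullet$] each is smooth for $t>0$, has $\BB^{a}\in C([0,T_{a}];L^{2})$, and satisfies \eqref{eqn:Energy} with equality; and
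\item[$\bullet$] for some $\delta>0$,
\begin{equation}
\label{eqn:Rates}
\norm{\BB^{a}(t)}_{L^{\infty}}\leq C_{a}t^{-1/2},\quad
\norm{\uu^{a}(t)}_{L^{\infty}}+t^{1/2}\norm{\Grad\uu^{a}(t)}_{L^{\infty}}\leq C_{a}t^{-1/2+\delta}.
\end{equation}
\end{itemize}
If instead $\BB_{0}\in H^{1/2}_{\sigma}$, then there is a $T>0$ for which \eqref{eqn:SM} has exactly one Leray--Hopf solution on $[0,T]$.
\end{theorem}

Each of these solutions can be continued beyond $T_{a}$ as a weak solution, by the existence theorem of \cite{MRR}. Earlier work on uniqueness for \eqref{eqn:SM} in three dimensions has largely dealt with versions in which the diffusion is strengthened; see \cite{JiTan} and \cite{KimKwon}.

For the Navier--Stokes equations, Jia and \v{S}ver\'ak~\cite{JS} proposed deducing non-uniqueness from the instability of a self-similar solution, and Albritton, Bru\'e and Colombo~\cite{ABC} did so with an external force. Unforced examples were obtained with computer assistance in \cite{HWY} and \cite{CIJP}, and by an analytic cascade construction in \cite{HQSZ}; a further construction, due to Buckmaster, Coiculescu and Li, is described in \cite{GYSHA}. For the full MHD system, see \cite{XuZhang} for forced Leray solutions and \cite{Dai} for another non-uniqueness scenario.

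These results do not transfer to \eqref{eqn:SM}. The full MHD system contains the Navier--Stokes equations as the case $\BB=0$, whereas in \eqref{eqn:SM} that case forces $\uu=0$. Moreover, Theorem~\ref{thm:Main} describes behaviour that the Navier--Stokes equations exclude. By \eqref{eqn:Rates}, all our velocities generate bi-Lipschitz flows and lie in $L^{2}(0,T;L^{\infty})$, which is one of the Ladyzhenskaya--Prodi--Serrin uniqueness classes.

The mechanism is magnetic. Our initial field is, near the origin, essentially tangent to concentric spheres, and it oscillates rapidly in the radial direction. On average it acts as a stack of spherical membranes whose tension decays through resistivity. Where the stack is squeezed, the oscillation becomes finer and the tension decays faster. The rest of each membrane then pulls fluid away from that place, which squeezes the stack further. Magnetic tension would normally oppose such a motion, but for displacements of angular degree one the restoring force vanishes identically. The averaged linear problem then reduces to an integral equation with a positive kernel, and this has a solution that grows from zero.

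Several of our tools are borrowed. The use of a growing self-similar mode comes from \cite{JS}, and that of high-order approximate solutions from Grenier~\cite{Grenier}. Oscillatory data whose averaged stress drives larger scales were used to prove non-uniqueness by Coiculescu and Palasek~\cite{CP}. Describing perturbations by a displacement is classical in MHD stability theory~\cite{BFKK}, and our displacement diffuses, as in Constantin~\cite{Constantin}.

The argument is organised as follows.
\begin{itemize}
\item Section~\ref{sec:Prelim} sets up the classes of fields in which we work.
\item Section~\ref{sec:Shells} constructs the shells and a first approximate solution.
\item Section~\ref{sec:Linear} analyses the averaged linear problem, finds its growing mode, and compares it with the true linearisation.
\item Section~\ref{sec:Approx} produces approximate solutions of arbitrarily high order that contain any multiple of this mode.
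\item Section~\ref{sec:Exact} corrects them to exact solutions, and proves uniqueness in $H^{1/2}$.
\end{itemize}

\section{Graded estimates and fields of finite degree}
\label{sec:Prelim}

Rescaling $t$, $\uu$, $p$ and $\BB$, we take $\nu=\eta=1$. We write $\norm{\cdot}$ for the norm of $L^{2}(\R^{3})$, and $f\lesssim g$ for $f\leq Cg$ with $C$ independent of $x$ and $t$. Our conventions are $(\Grad\vv)_{il}=\pd_{l}v_{i}$ and $(\Div F)_{i}=\pd_{l}F_{il}$; repeated Cartesian indices $i,l$ are summed. The bracket of two divergence-free fields,
\[
[\XX,\YY]=(\XX\cdot\Grad)\YY-(\YY\cdot\Grad)\XX=\Div(\YY\otimes\XX-\XX\otimes\YY),
\]
is again divergence-free.

\subsection{The Stokes and heat operators}

Let $V$ be the Hilbert space of divergence-free $\vv\in L^{6}$ with finite norm $\norm{\Grad\vv}$. For a matrix field $F\in L^{2}$, define $KF\in V$ by
\[
\int\Grad KF:\Grad\bphi=-\int F:\Grad\bphi\qquad\text{for all }\bphi\in V.
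\]
There is a pressure $q\in L^{2}$ with $\Div(\Grad KF-qI+F)=0$, and both $\Grad KF$ and $q$ are obtained from $F$ by bounded Fourier multipliers. We also set
\[
\cD f(t)=\int_{0}^{t}e^{(t-\tau)\Laplace}f(\tau)\,\rd\tau .
\]
For a field on $\R^{3}\times(0,1]$ that is continuous together with all its spatial derivatives, we write
\[
f=O_{p}(t^{a})\quad\text{if}\quad\norm{\Grad^{d}f(t)}_{L^{p}}\leq C_{d}\,t^{a-d/2}\ \text{ for every }d\geq0.
\]
A derivative lowers the exponent by $1/2$, and $O_{\infty}(t^{a})\,O_{p}(t^{b})=O_{p}(t^{a+b})$.

\begin{lemma}
\label{lem:Graded}
\begin{enumerate}
\item If $f=O_{2}(t^{a})$, then $f=O_{\infty}(t^{a-3/4})$. If $\bxi(t)\in V$ and $\Grad\bxi=O_{2}(t^{a})$, then $\bxi=O_{6}(t^{a})$ and $\bxi=O_{\infty}(t^{a-1/4})$.
\item If $f=O_{2}(t^{a})$ with $a>-1$, then $\cD f=O_{2}(t^{a+1})$.
\item If $f=O_{2}(t^{b})$ for some $b$, and $\norm{f(t)}\lesssim t^{a}$, then $f=O_{2}(t^{a'})$ for all $a'<a$.
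\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the Sobolev and Agmon inequalities. For (2), split the integral at $t/2$ and let the derivatives fall on the heat kernel in the first half. For (3), interpolate $\norm{\Grad^{d}f}$ between $\norm{f}$ and $\norm{\Grad^{d'}f}$ with $d'$ large.
\end{proof}

\subsection{Fields of finite degree}

Put $r=|x|$, $\nn=x/r$ and $\Pi=I-\nn\otimes\nn$. For $j=1,2,3$ let $\XX_{j}=\ee_{j}\times x$ and $Z_{j}=\XX_{j}\cdot\Grad$. Then
\begin{equation}
\label{eqn:Isotropy}
\sum_{j}\XX_{j}\otimes\XX_{j}=r^{2}\Pi.
\end{equation}
The rotation group acts on scalar, vector and matrix fields. A field has \emph{degree at most $\ell$} if only the irreducible representations of dimension at most $2\ell+1$ occur in it; for time-dependent fields $\ell$ must not depend on $t$. Products and derivatives of fields of finite degree have finite degree. Linear operators that commute with rotations, such as $K$ and $\cD$, do not increase the degree. We write $V_{\ell}$ for the fields in $V$ of degree at most $\ell$.

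On each sphere $\{|x|=r\}$ the Cartesian components of such a field are sums of spherical harmonics of degree at most $\ell+2$. Hence $Z_{j}$ acts boundedly on them in $L^{2}$ of the sphere, uniformly in $r$. For $\bxi\in V$ we define the radial strain
\[
\gamma(\bxi)=\nn\cdot(\Grad\bxi)\nn=-\Pi:\Grad\bxi=-r^{-2}\sum_{j}\XX_{j}\cdot Z_{j}\bxi .
\]
The last expression contains no radial derivative. Together with \eqref{eqn:Isotropy} and Hardy's inequality $\norm{\bxi/r}\leq2\norm{\Grad\bxi}$, it gives the following.

\begin{lemma}
\label{lem:Degree}
For $\bxi\in V_{\ell}$ and any radial weight $\omega\geq0$,
\[
\norm{\omega\,\Grad\bxi\,\Pi}+\norm{\omega\,\gamma(\bxi)}\leq C_{\ell}\norm{\omega\,\bxi/r},\qquad
\norm{r\Grad\gamma(\bxi)}\leq C_{\ell}\norm{\Grad\bxi}.
\]
\end{lemma}

\section{Nested magnetic shells}
\label{sec:Shells}

Fix $0<\delta<1/60$, and define
\[
\beta=\tfrac12-10\delta,\qquad k(r)=r^{-1/(2\beta)},\qquad\text{so that}\quad r^{-1}=k^{1-20\delta}.
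\]
Let $S_{1}(r)$ and $S_{2}(r)$ be primitives of $k$ and $k^{1-2\delta}$. Let $\chi$ be smooth, real and $3$-periodic, with support in $(0,1)+3\mathbb{Z}$, and such that $\chi^{2}$ has mean $2$. Let $\zeta(r)$ be a smooth cutoff, equal to $1$ near $r=0$ and supported in $[0,1)$. Our initial field is $\BB_{0}=\HH_{0}+\GG_{0}$, where
\begin{equation}
\label{eqn:Data}
\HH_{0}=\sqrt{\mu}\,\zeta\,k\cos S_{1}\sum_{j=1}^{3}\chi(S_{2}-j)\,\ee_{j}\times\nn
\end{equation}
and $\GG_{0}$ is any divergence-free field of finite degree that lies in every $H^{d}$. The constant $\mu=\mu(\delta)>0$ will be chosen in Proposition~\ref{prop:Mode}. We put $\GG=e^{t\Laplace}\GG_{0}$. The mean tension of the shells and the pressure that balances it are
\begin{equation}
\label{eqn:Mean}
m=\mu k^{2}e^{-2k^{2}t},\qquad p_{0}=\int_{r}^{\infty}2m(\rho,t)\frac{\rd\rho}{\rho}=\frac{\beta\mu}{t}\big(1-e^{-2k^{2}t}\big).
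\end{equation}
Note that $tk^{2}$, $tm$ and $tp_{0}$ depend only on $x/t^{\beta}$, and that $p_{0}=O_{\infty}(t^{-1})$.

We write $f\prec k^{a}$ if $f$ vanishes for $r\geq2$ and $|\Grad^{d}f|\leq C_{d}k^{a+d}e^{-k^{2}t/2}$ for all $d$. By scaling,
\begin{equation}
\label{eqn:Convert}
f\prec k^{a}\quad\Longrightarrow\quad
\begin{cases}
f=O_{\infty}(t^{-a/2})&\text{if }a\geq0,\\
f=O_{2}(t^{3/4-a/2-15\delta})&\text{if }a>3\beta,\\
f=O_{2}(1)&\text{if }a<3\beta.
\end{cases}
\end{equation}
Our restriction on $\delta$ says that $3\beta>1$.

\subsection{Resistive decay of the shells}

\begin{lemma}
\label{lem:H}
There is a field $\HH=\sum_{j}\Omega_{j}(r,t)\XX_{j}$, tending to $\HH_{0}$ in $L^{2}$ as $t\to0$, with the following properties, in which a prime denotes $\pd_{r}$.
\begin{enumerate}
\item The $\Omega_{j}$ have disjoint supports in $r>0$, $r\Omega_{j}\prec k$, and $(\pd_{t}-\Laplace)\HH\prec1$.
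\item $\pd_{i}\HH-n_{i}\sum_{j}\Omega_{j}'\XX_{j}\prec k^{2-20\delta}$ and $\pd_{i}\pd_{l}\HH+k^{2}n_{i}n_{l}\HH\prec k^{3-2\delta}$.
\item We have $\Omega_{j}^{2}=r^{-2}\bar m+o_{j}$, where $\bar m(r,t)$ is independent of $j$ and satisfies $\bar m-\zeta^{2}m\prec k^{2-2\delta}$. For $b\in\R$, $d\geq1$ and $r\leq2$, the $d$-fold primitive of $k^{b}o_{j}$ from $r=0$ is bounded by $Cr^{-2}k^{b+2-d(1-2\delta)}e^{-k^{2}t/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $P(r,t,y)$ an \emph{amplitude of size $k^{a}$} if it is $3$-periodic in $y$, vanishes for $r\geq1$, and all derivatives $(r\pd_{r})^{d}\pd_{y}^{d'}P$ are bounded by multiples of $k^{a}e^{-k^{2}t/2}$. When $y=S_{2}-j$, differentiation in $r$ acts on amplitudes as $\mathfrak{d}=\pd_{r}+k^{1-2\delta}\pd_{y}$, which multiplies the size by $k^{1-2\delta}$.

We have $\Laplace(f\XX_{j})=(f''+4f'/r)\XX_{j}$ for radial $f$. So $\pd_{t}-\Laplace$ acts on the amplitude of $e^{\ri S_{1}}P\XX_{j}$ as $\pd_{t}+k^{2}-\mathcal{L}$, where
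\[
\mathcal{L}=(\ri k+\mathfrak{d})^{2}+k^{2}+4r^{-1}(\ri k+\mathfrak{d})
\]
multiplies the size by $k^{2-2\delta}$. Define
\[
P_{0}=\sqrt{\mu}\,\zeta\,\frac{k}{r}\,\chi(y)e^{-k^{2}t},\qquad
P_{d+1}=\int_{0}^{t}e^{-k^{2}(t-\tau)}\mathcal{L}P_{d}\,\rd\tau .
\]
Then $P_{d}$ has size $r^{-1}k^{1-2d\delta}$ and vanishes for $y\notin\operatorname{supp}\chi$. Take $P=P_{0}+\dots+P_{J}$ with $2J\delta\geq3$, and set $\Omega_{j}=\operatorname{Re}\big(e^{\ri S_{1}}P(r,t,S_{2}-j)\big)$. Since $(\pd_{t}+k^{2}-\mathcal{L})P=-\mathcal{L}P_{J}$, we obtain (1). Part (2) follows by differentiation, and the convergence to $\HH_{0}$ by dominated convergence.

For (3), let $\bar m$ be the mean in $y$ of $\frac12r^{2}|P|^{2}$; the contribution of $P_{0}$ alone is $\zeta^{2}m$. Then $k^{b}o_{j}$ is the real part of $e^{2\ri S_{1}}Q+\tilde Q$, where $Q$ and $\tilde Q$ have size $r^{-2}k^{b+2}$ and $\tilde Q$ has mean zero. Writing $\pd_{y}^{-1}$ for the primitive with mean zero, we have
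\begin{align*}
e^{2\ri S_{1}}Q&=\frac{\rd}{\rd r}\Big(e^{2\ri S_{1}}\frac{Q}{2\ri k}\Big)-e^{2\ri S_{1}}\mathfrak{d}\frac{Q}{2\ri k},\\
\tilde Q&=\frac{\rd}{\rd r}\big(k^{2\delta-1}\pd_{y}^{-1}\tilde Q\big)-\pd_{r}\big(k^{2\delta-1}\pd_{y}^{-1}\tilde Q\big).
\end{align*}
In each identity the primitive and the remainder have the same form as the left-hand side. The primitive is smaller by at least $k^{-(1-2\delta)}$, and the remainder by at least $k^{-2\delta}$. Repeating this, we reach remainders bounded by $r^{N}e^{-k^{2}t/2}$ with $N$ as large as we please. These can be integrated directly, because $e^{-k^{2}t/2}$ increases with $r$.
\end{proof}

In particular $\HH=O_{\infty}(t^{-1/2})$ and $\HH=O_{2}(1)$. We can write
\[
r^{2}\Omega_{j}^{2}-m=r^{2}o_{j}+(\bar m-\zeta^{2}m)-(1-\zeta^{2})m,
\]
and $k^{b}(1-\zeta^{2})m$ is bounded for $b\geq0$. Part (3) therefore gives
\begin{equation}
\label{eqn:Average}
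\bigg|\int_{0}^{r}k^{b}\,(\rho^{2}\Omega_{j}^{2}-m)\,\rd\rho\bigg|\lesssim r\,t^{-1-b/2+\delta}\qquad\text{for all }r>0\text{ and }b=0,2.
\end{equation}

\subsection{A first approximate solution}

\begin{definition}
\label{def:Approx}
An \emph{approximate solution of order $\lambda>0$} consists of fields $(\uu,p,\BB,R,\EE)$ of finite degree on $\R^{3}\times(0,1]$, with $\uu(t)\in V$ and $\Div\BB=0$, such that
\begin{gather}
\Div(\Grad\uu-pI+\BB\otimes\BB)=\Div R,\qquad\pd_{t}\BB+[\uu,\BB]-\Laplace\BB=\EE,\notag\\
\uu,\ \BB-\HH=O_{\infty}(t^{-1/2+\delta}),\qquad p-p_{0}=O_{\infty}(t^{-1+\delta}),\label{eqn:Close}\\
\Grad\uu=O_{2}(t^{-1}),\qquad\BB-\HH-\GG=O_{2}(t^{\delta}),\label{eqn:Finite}\\
R=O_{2}(t^{-1/4+\lambda}),\qquad\EE=O_{2}(t^{-3/4+\lambda}).\notag
\end{gather}
\end{definition}

The value $\lambda=0$ would correspond to errors of scale-invariant size.

\begin{proposition}
\label{prop:First}
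There is an approximate solution of order $2\delta$.
\end{proposition}

\begin{proof}
Let $\YY_{j}=\ee_{j}\times\XX_{j}$, so that $\sum_{j}\YY_{j}=-2x$. The supports of the $\Omega_{j}$ are disjoint, and hence
\[
(\HH\cdot\Grad)\HH=\sum_{j}\Omega_{j}^{2}\YY_{j}=\sum_{j}o_{j}\YY_{j}-\frac{2\bar m}{r}\nn .
\]
Let $\Phi_{j}$ be the threefold primitive of $o_{j}$, multiplied by a cutoff equal to $1$ on $[0,1]$ and supported in $[0,2)$. By Lemma~\ref{lem:H},
\[
\Phi_{j}\prec k^{1-34\delta},\qquad\Phi_{j}'\prec k^{2-36\delta},\qquad\Phi_{j}''\prec k^{3-38\delta},\qquad\Phi_{j}'''-o_{j}\prec1.
\]
Set $\BB=\HH+\GG$ and
\begin{align*}
\uu&=\sum_{j}\Curl(\Phi_{j}\,\nn\times\YY_{j})=\sum_{j}\big(-\Phi_{j}'\,\Pi\YY_{j}+\Phi_{j}\Curl(\nn\times\YY_{j})\big),\\
p&=\int_{r}^{\infty}2\bar m\,\frac{\rd\rho}{\rho}+\sum_{j}\Phi_{j}''\,\nn\cdot\YY_{j}.
\end{align*}
Then $\uu,Z_{j}\uu\prec k^{1-16\delta}$, $\uu\cdot\nn\prec k^{1-34\delta}$ and $r\Phi_{j}''\prec k^{2-18\delta}$. Also $\int_{0}^{\infty}|\bar m-m|\,\rd\rho/\rho\lesssim t^{-1+\delta}$. So \eqref{eqn:Close} and \eqref{eqn:Finite} follow from \eqref{eqn:Convert}.

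The error in the induction equation is $\EE=(\pd_{t}-\Laplace)\HH+[\uu,\GG]+[\uu,\HH]$. The first two terms are $\prec k^{2}$, and
\[
[\uu,\HH]=\sum_{j}\big((\uu\cdot\nn)\Omega_{j}'\XX_{j}+\Omega_{j}\,\ee_{j}\times\uu-\Omega_{j}Z_{j}\uu\big)\prec k^{3-34\delta}.
\]
Thus $\EE=O_{2}(t^{-3/4+2\delta})$ by \eqref{eqn:Convert}.

In the Stokes equation the leading terms cancel. Indeed,
\begin{align*}
\ff&:=\Laplace\uu-\Grad p+(\HH\cdot\Grad)\HH\\
&\phantom{:}=\sum_{j}\big((o_{j}-\Phi_{j}''')\YY_{j}+\Phi_{j}''\hh_{j,0}+\Phi_{j}'\hh_{j,1}+\Phi_{j}\hh_{j,2}\big),
\end{align*}
where $\hh_{j,d}$ is smooth away from the origin and homogeneous of degree $-d$. We write $\Phi_{j}''\hh_{j,0}=\Div(\Phi_{j}'\hh_{j,0}\otimes\nn)-\Phi_{j}'\Div(\hh_{j,0}\otimes\nn)$ and use Hardy's inequality to obtain
\[
\norm{\ff}_{\dot H^{-1}}\lesssim1+\sum_{j}\big(\norm{\Phi_{j}'}+\norm{\Phi_{j}/r}\big)\lesssim t^{-1/4+3\delta}.
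\]
By Lemma~\ref{lem:Graded}(3), $\Grad\Laplace^{-1}\ff=O_{2}(t^{-1/4+2\delta})$. Since $\BB\otimes\BB-\HH\otimes\HH=O_{2}(1)$, we may take $R=\Grad\Laplace^{-1}\ff+\BB\otimes\BB-\HH\otimes\HH$.
\end{proof}

\section{The linearised problem}
\label{sec:Linear}

Let $\ww(t)\in V_{\ell}$ be a velocity that is integrable in time, and put $\bxi_{0}=\int_{0}^{t}\ww$ and $\bXi_{0}=\int_{0}^{t}\bxi_{0}$. We will see that the averaged response of the shells to $\ww$ is the velocity
\[
\cT_{0}\ww=K\big(m\Grad\bxi_{0}\,\Pi+p_{0}\Grad\bxi_{0}^{T}+4k^{2}m\,\gamma(\bXi_{0})\Pi\big)\in V_{\ell}.
\]
Equivalently, $\int\Grad\cT_{0}\ww:\Grad\bphi=-\mathcal{E}(\bxi_{0},\bphi)+\mathcal{R}(\bXi_{0},\bphi)$, where
\begin{align*}
\mathcal{E}(\bxi,\bphi)&=\int m\,(\Grad\bxi\,\Pi):(\Grad\bphi\,\Pi)+p_{0}\,\pd_{i}\xi_{l}\,\pd_{l}\varphi_{i},\\
\mathcal{R}(\bxi,\bphi)&=\int4k^{2}m\,\gamma(\bxi)\gamma(\bphi).
\end{align*}
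These symmetric forms describe the elastic and the resistive response respectively. Since $\Grad p_{0}=-2m\nn/r$,
\begin{equation}
\label{eqn:Pressure}
\int p_{0}\,\pd_{i}\xi_{l}\,\pd_{l}\varphi_{i}=\int\frac{2m}{r}\,\nn\cdot(\bxi\cdot\Grad)\bphi .
\end{equation}
So by Lemma~\ref{lem:Degree}, for $\bxi,\bphi\in V_{\ell}$,
\begin{equation}
\label{eqn:Forms}
|\mathcal{E}(\bxi,\bphi)|+t|\mathcal{R}(\bxi,\bphi)|\lesssim\norm{(1+tk^{2})m\,\bxi/r}\,\norm{\Grad\bphi}.
\end{equation}
The first factor on the right is bounded both by $Ct^{-1}\norm{\Grad\bxi}$ and by $Ct^{-1-\beta}\norm{\bxi}$. Using the first bound, and then the second with $\bxi$ and $\bphi$ exchanged, we obtain
\begin{equation}
\label{eqn:Smoothing}
\norm{\Grad\cT_{0}\ww(t)}+t^{\beta}\norm{\Grad^{2}\cT_{0}\ww(t)}\lesssim\frac1t\int_{0}^{t}\norm{\Grad\ww}\,\rd\tau .
\end{equation}
We will use the dilations $U_{t}\WW(x)=t^{-\beta/2}\WW(x/t^{\beta})$, which are isometries of $V_{\ell}$ and of $L^{6}$.

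\subsection{A growing mode}

\begin{proposition}
\label{prop:Mode}
There exist $\mu>0$ and a non-zero $\WW\in V_{1}$ such that $\ww_{*}(t)=t^{3/4}U_{t}\WW$ satisfies $\ww_{*}=\cT_{0}\ww_{*}$.
\end{proposition}

\begin{proof}
The fields in $V_{1}$ that are invariant under all orthogonal maps fixing $\ee_{3}$ are those of the form
\begin{equation}
\label{eqn:Dipole}
\bxi=\alpha(r)\ee_{3}+\tfrac12rg(r)\,\Pi\ee_{3},\qquad g=\alpha'.
\end{equation}
This class is preserved by $\cT_{0}$, so it suffices to use test fields of the same form. For \eqref{eqn:Dipole} we have $\bxi\cdot\nn=\alpha n_{3}$, $\gamma(\bxi)=gn_{3}$ and $\Curl\bxi=\frac12(4g+rg')\,\nn\times\ee_{3}$. Moreover,
\[
|\Grad\bxi\,\Pi|^{2}=\tfrac14g^{2}(1+n_{3}^{2}),\qquad
\nn\cdot(\bxi\cdot\Grad)\bxi=\alpha gn_{3}^{2}-\tfrac12g\big(\alpha+\tfrac12rg\big)(1-n_{3}^{2}).
\]
The spherical means of these two quantities are $g^{2}/3$ and $-rg^{2}/6$. By \eqref{eqn:Pressure} it follows that $\mathcal{E}(\bxi,\bxi)=0$. Being symmetric, $\mathcal{E}$ vanishes on the whole class.

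If $\bphi$ has profile $h$ in place of $g$, then
\begin{align*}
\int\Grad\bxi:\Grad\bphi&=\frac{2\pi}{3}\int_{0}^{\infty}(r^{4}g'h'+4r^{2}gh)\,\rd r,\\
\mathcal{R}(\bxi,\bphi)&=\frac{2\pi}{3}\int_{0}^{\infty}8r^{2}k^{2}m\,gh\,\rd r .
\end{align*}
If $\WW$ has profile $g$, then $\ww_{*}(t)$ has profile $t^{15\delta}g(r/t^{\beta})$. By scaling it is enough to satisfy $\ww_{*}=\cT_{0}\ww_{*}$ at $t=1$, where it reads
\[
-(r^{4}g')'+4r^{2}g=8\mu r^{2}\omega(r)\int_{0}^{1}(1-\tau)\tau^{15\delta}g(r/\tau^{\beta})\,\rd\tau,\qquad\omega=k^{4}e^{-2k^{2}}.
\]
The operator on the left annihilates $r$ and $r^{-4}$. So it suffices to solve $g=\mu\mathcal{G}g$, where
\[
\mathcal{G}g(r)=\frac85\int_{0}^{\infty}\frac{\min(r,\rho)}{\max(r,\rho)^{4}}\,\rho^{2}\omega(\rho)\int_{0}^{1}(1-\tau)\tau^{15\delta}g(\rho/\tau^{\beta})\,\rd\tau\,\rd\rho .
\]
The weight $\omega$ vanishes to infinite order at $0$, and $\omega\leq\rho^{-2/\beta}$ with $2/\beta>4$. Hence
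\begin{equation}
\label{eqn:Profile}
|\mathcal{G}g|+r|(\mathcal{G}g)'|\lesssim\min(r,r^{-4})\sup|g|,
\end{equation}
and $\mathcal{G}$ is a compact positive operator on $C_{0}(0,\infty)$.

If $g\geq0$ is non-zero and has compact support, then $\mathcal{G}g>0$ everywhere. So $\mathcal{G}g\geq cg$ for some $c>0$, and the spectral radius of $\mathcal{G}$ is at least $c$. The Krein--Rutman theorem~\cite{KR} states that the spectral radius of a compact positive operator on a Banach lattice, if non-zero, is an eigenvalue with a non-negative eigenvector. Call this eigenvalue $1/\mu$ and the eigenvector $g$. With $\alpha=-\int_{r}^{\infty}g$, the field \eqref{eqn:Dipole} lies in $V_{1}$ by \eqref{eqn:Profile}, and it is the required $\WW$.
\end{proof}

We fix this value of $\mu$ from now on.

\subsection{Solvability of the averaged problem}

\begin{lemma}
\label{lem:Fredholm}
Fix $\ell$. For all but finitely many $\lambda>0$, the operator $I-\cT_{0}$ is invertible on the space $\mathcal{Y}_{\lambda}$ of functions $\ww\colon(0,\infty)\to V_{\ell}$ such that $t^{1/4-\lambda}\norm{\Grad\ww(t)}\in L^{2}(\rd t/t)$.
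\end{lemma}

\begin{proof}
Let $A_{1}$ and $A_{2}$ be the operators on $V_{\ell}$ that represent $-\mathcal{E}$ and $\mathcal{R}$ at $t=1$. The weight $(1+k^{2})m$ tends to zero as $r\to0$ and as $r\to\infty$. So $A_{1}$ and $A_{2}$ are compact, by \eqref{eqn:Forms}, Hardy's inequality and Rellich's theorem. If we write $\ww(t)=t^{-1/4}U_{t}\WW(\log t)$, then $\cT_{0}$ acts on $\WW$ as convolution with
\[
\mathcal{K}(\sigma)=\mathbf{1}_{\sigma>0}\,e^{-3\sigma/4}\big(A_{1}+(1-e^{-\sigma})A_{2}\big)U_{e^{-\sigma}} .
\]
Since the $A_{i}$ are compact and the dilations form a strongly continuous unitary group, $\mathcal{K}$ is norm-continuous for $\sigma>0$.

The Laplace transform $\hat{\mathcal{K}}(z)$ is therefore compact and analytic for $\operatorname{Re}z>-3/4$. By the Riemann--Lebesgue lemma it tends to zero in norm as $|z|\to\infty$ in $\operatorname{Re}z\geq0$. By the analytic Fredholm theorem (Theorem~VI.14 in \cite{RS}), $I-\hat{\mathcal{K}}(z)$, being invertible somewhere, is invertible off a discrete set. Only finitely many points of that set have $\operatorname{Re}z\geq0$. The inverse is bounded on any line $\operatorname{Re}z=\lambda>0$ that avoids them, and Plancherel's theorem completes the proof.
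\end{proof}

\subsection{Comparison with the oscillatory problem}

For $\ww(t)\in V_{\ell}$ with $\Grad\ww=O_{2}(t^{-1/4+\lambda})$, where $\lambda>0$, define
\begin{equation}
\label{eqn:True}
\begin{gathered}
\bxi=\cD\ww,\qquad\cc_{\ww}=-2\cD[\pd_{i}\bxi,\pd_{i}\HH],\\
\cT\ww=K\big(\Grad\bxi\,(\HH\otimes\HH)+p_{0}\Grad\bxi^{T}+\HH\otimes\cc_{\ww}+\cc_{\ww}\otimes\HH\big).
\end{gathered}
\end{equation}
This is the operator that will appear in Section~\ref{sec:Approx}. By Lemma~\ref{lem:Graded},
\[
\Grad\bxi=O_{2}(t^{3/4+\lambda}),\qquad\cc_{\ww}=O_{2}(t^{1/4+\lambda}),\qquad\Grad\cT\ww=O_{2}(t^{-1/4+\lambda}).
\]

\begin{proposition}
\label{prop:Compare}
For such $\ww$, we have $\norm{\Grad(\cT\ww-\cT_{0}\ww)(t)}\lesssim t^{-1/4+\lambda+\delta}$.
\end{proposition}

\begin{proof}
Write $\kappa=t^{3/4+\lambda}$, $\bXi=\int_{0}^{t}\bxi$ and $g=2k^{2}\gamma(\bXi)$. By Lemma~\ref{lem:Degree},
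\[
\norm{k^{-2}g}+\norm{k^{-2}r\Grad g}\lesssim t\kappa .
\]

We first show that $\cc_{\ww}$ is close to $g\HH$. Call a term \emph{negligible} if it has the form $F_{0}+\Div F_{1}$ with $\norm{F_{0}}\lesssim t^{-3/2+\delta}\kappa$ and $\norm{F_{1}}\lesssim t^{-1+\delta}\kappa$. We have
\[
(\pd_{t}-\Laplace)\cc_{\ww}=-2\,\pd_{i}\xi_{l}\,\pd_{i}\pd_{l}\HH+2\,\pd_{l}(\pd_{i}H_{l}\,\pd_{i}\bxi).
\]
By Lemma~\ref{lem:H}(2), up to negligible terms the right-hand side equals
\[
2k^{2}\gamma(\bxi)\HH+2\sum_{j}\Omega_{j}'\,Z_{j}\pd_{r}\bxi .
\]
The sum is itself negligible, since $\Omega_{j}'\prec k^{3-20\delta}$ and $\bxi$ has finite degree. On the other hand,
\[
(\pd_{t}-\Laplace)(g\HH)=2k^{2}\gamma(\bxi)\HH+g\,(\pd_{t}-\Laplace)\HH-(\Grad g\cdot\Grad)\HH-\Div(\HH\otimes\Grad g).
\]
The last three terms are negligible, because
\[
k^{2}(\pd_{t}-\Laplace)\HH\prec k^{2},\qquad k^{2}r^{-1}\Grad\HH\prec k^{5-20\delta},\qquad k^{2}r^{-1}\HH\prec k^{4-20\delta}.
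\]
Both $\cc_{\ww}$ and $g\HH$ tend to zero in $L^{2}$ as $t\to0$, so Duhamel's formula gives $\norm{\cc_{\ww}-g\HH}\lesssim t^{-1/2+\delta}\kappa$. Up to an error of $Ct^{-1+\delta}\kappa$ in $L^{2}$, the stress in \eqref{eqn:True} is therefore
\[
(\Grad\bxi+2gI)(\HH\otimes\HH)+p_{0}\Grad\bxi^{T}.
\]

Next we replace $\HH\otimes\HH$ by $m\Pi$. All the fields involved have finite degree, so we need only test with $\bphi\in V_{\ell'}$ for a fixed $\ell'$. By \eqref{eqn:Isotropy}, the error made is
\[
\sum_{j}\int_{S^{2}}\int_{0}^{\infty}(r^{2}\Omega_{j}^{2}-m)\big(f_{j,1}+4k^{2}f_{j,2}\big)\,\rd r\,\rd S,
\]
where $f_{j,1}=Z_{j}\bxi\cdot Z_{j}\bphi$ and $f_{j,2}=\gamma(\bXi)\,\XX_{j}\cdot Z_{j}\bphi$. The boundedness of $Z_{j}$, Lemma~\ref{lem:Degree} and Hardy's inequality give
\[
\iint r|\pd_{r}f_{j,1}|\,\rd r\,\rd S\lesssim\kappa\norm{\Grad\bphi},\qquad
\iint r|\pd_{r}f_{j,2}|\,\rd r\,\rd S\lesssim t\kappa\norm{\Grad\bphi}.
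\]
We integrate by parts in $r$, which is justified by applying radial cutoffs to $\bphi$. By \eqref{eqn:Average}, the error is at most $Ct^{-1+\delta}\kappa\norm{\Grad\bphi}$.

We now have the stress that defines $\cT_{0}\ww$, with $(\bxi,\bXi)$ in place of $(\bxi_{0},\bXi_{0})$. Since $\norm{(e^{\tau\Laplace}-I)\vv}\leq\tau^{1/2}\norm{\Grad\vv}$, we have $\norm{\bxi-\bxi_{0}}+t^{-1}\norm{\bXi-\bXi_{0}}\lesssim t^{1/2}\kappa$. By \eqref{eqn:Forms}, this last replacement costs $Ct^{-1/2-\beta}\kappa=Ct^{-1+10\delta}\kappa$.
\end{proof}

\section{Approximate solutions of higher order}
\label{sec:Approx}

A small displacement of the shells changes $\BB$ a great deal, because it shifts the phase of the oscillation. We avoid the resulting loss by moving the whole approximate solution with the displacement.

\subsection{Displacing a solution}

For any triple $(\uu,p,\BB)$ with $\uu$ and $\BB$ divergence-free, write
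\[
\Sigma=\Grad\uu-pI+\BB\otimes\BB,\qquad\LL=\pd_{t}\BB+[\uu,\BB]-\Laplace\BB .
\]
Given a divergence-free $\bxi$, put $\cA F=F\,\Grad\bxi^{T}-(\bxi\cdot\Grad)F$ for matrix fields $F$. Then
\begin{equation}
\label{eqn:DivA}
\Div\cA F=-(\bxi\cdot\Grad)\Div F .
\end{equation}

\begin{lemma}
\label{lem:Variation}
Let $\bxi$ and $\cc$ be divergence-free, and let $\ww=(\pd_{t}-\Laplace)\bxi$. If $(\uu,p,\BB)$ varies with a parameter $\sigma$ according to
\begin{equation}
\label{eqn:Flow}
\pd_{\sigma}\uu=\ww+[\uu,\bxi],\qquad\pd_{\sigma}p=q-\bxi\cdot\Grad p,\qquad\pd_{\sigma}\BB=\cc+[\BB,\bxi],
\end{equation}
then $\pd_{\sigma}\Sigma=\cA\Sigma+N$ and $\pd_{\sigma}\LL=[\LL,\bxi]+\MM$, where
\begin{align*}
N&=\Grad\ww-qI+\Grad\bxi\,(\BB\otimes\BB)+p\Grad\bxi^{T}+\BB\otimes\cc+\cc\otimes\BB\\
&\qquad+\Grad\big((\uu\cdot\Grad)\bxi\big)-\Grad\uu\,(\Grad\bxi+\Grad\bxi^{T}),\\
\MM&=(\pd_{t}-\Laplace)\cc+2[\pd_{i}\bxi,\pd_{i}\BB]+[\uu,\cc].
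\end{align*}
\end{lemma}

\begin{proof}
The first identity follows on adding $\pd_{\sigma}(-pI)$ to
\begin{align*}
\pd_{\sigma}\Grad\uu&=\Grad\ww+\Grad\big((\uu\cdot\Grad)\bxi\big)-\Grad\uu\,\Grad\bxi-(\bxi\cdot\Grad)\Grad\uu,\\
\pd_{\sigma}(\BB\otimes\BB)&=\BB\otimes\cc+\cc\otimes\BB+\Grad\bxi\,(\BB\otimes\BB)+\cA(\BB\otimes\BB).
\end{align*}
For the second, let $D=\pd_{t}+[\uu,\cdot\,]-\Laplace$, so that $\LL=D\BB$ and $\pd_{\sigma}\uu=D\bxi$. The Jacobi identity gives
\[
D[\bxi,\BB]=[D\bxi,\BB]+[\bxi,D\BB]-2[\pd_{i}\bxi,\pd_{i}\BB].
\]
Substituting this into $\pd_{\sigma}\LL=D\cc-D[\bxi,\BB]+[D\bxi,\BB]$ yields the result.
\end{proof}

The useful feature of $N$ and $\MM$ is that $\bxi$ enters them only through its derivatives.

\subsection{The iteration}

Given an approximate solution, define
\begin{equation}
\label{eqn:Source}
\cc_{\EE}=-\cD\EE,\qquad\ff=K(R+\HH\otimes\cc_{\EE}+\cc_{\EE}\otimes\HH).
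\end{equation}
If its order is $\lambda$, then $\cc_{\EE}=O_{2}(t^{1/4+\lambda})$ and $\Grad\ff=O_{2}(t^{-1/4+\lambda})$.

\begin{proposition}
\label{prop:Step}
Let $(\uu,p,\BB,R,\EE)$ be an approximate solution of order $\lambda\geq\delta$. Suppose that $\ww_{0}(t)\in V_{\ell}$ satisfies $\ww_{0}-\cT_{0}\ww_{0}=\ff$ and $\int_{0}^{t}\norm{\Grad\ww_{0}}\lesssim t^{3/4+\lambda}$ on $(0,1]$. Then there is an approximate solution of order $\lambda+\delta/2$ whose velocity $\tilde\uu$ satisfies
\[
\norm{\tilde\uu-\uu-\ww_{0}}_{L^{6}}\lesssim t^{-1/4+\lambda+\delta}.
\]
\end{proposition}

\begin{proof}
We begin by solving the linear problem approximately. Set $\ww=\ff+e^{t\Laplace}\cT_{0}\ww_{0}$. By \eqref{eqn:Smoothing},
\begin{equation}
\label{eqn:Mollify}
\Grad\ww=O_{2}(t^{-1/4+\lambda}),\qquad\norm{\Grad(\ww-\ww_{0})}\lesssim t^{-1/4+\lambda+10\delta}.
\end{equation}
We have $\ww-\cT\ww-\ff=(I-\cT_{0})(\ww-\ww_{0})+(\cT_{0}-\cT)\ww$. So by Proposition~\ref{prop:Compare} and Lemma~\ref{lem:Graded}(3),
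\[
R^{\sharp}:=\Grad(\ww-\cT\ww-\ff)=O_{2}(t^{-1/4+\lambda+\delta/2}).
\]
Take $\bxi=\cD\ww$ and $\cc=\cc_{\ww}+\cc_{\EE}$. Let $q=O_{2}(t^{-1/4+\lambda})$ be the sum of the pressures associated with $\cT\ww$ and $\ff$. Write $N^{H}$ and $\MM^{H}$ for $N$ and $\MM$ with $(\uu,p,\BB)$ replaced by $(0,p_{0},\HH)$. By construction,
\begin{equation}
\label{eqn:Cancel}
\Div(R+N^{H})=\Div R^{\sharp},\qquad\EE+\MM^{H}=0 .
\end{equation}

Now solve \eqref{eqn:Flow}, together with
\[
\pd_{\sigma}R=\cA R+N,\qquad\pd_{\sigma}\EE=[\EE,\bxi]+\MM,
\]
in formal power series in $\sigma$, starting from the given fields at $\sigma=0$. A superscript $(d)$ will denote the coefficient of $\sigma^{d}$; each coefficient has finite degree. By Lemma~\ref{lem:Variation} and \eqref{eqn:DivA}, $\Div\Sigma=\Div R$ and $\LL=\EE$ as formal series.

By Lemma~\ref{lem:Graded} we have $\bxi=O_{\infty}(t^{1/2+\lambda})$, so each of the operators $\bxi\cdot\Grad$, $[\,\cdot\,,\bxi]$ and $\cA$ raises exponents by $\lambda$. Also $\ww,\cc=O_{\infty}(t^{-1/2+\lambda})$ and $q=O_{\infty}(t^{-1+\lambda})$. By induction,
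\begin{gather*}
\uu^{(d)},\ \BB^{(d)}=O_{\infty}(t^{-1/2+d\lambda}),\qquad p^{(d)}=O_{\infty}(t^{-1+d\lambda}),\\
\Grad\uu^{(d)}=O_{2}(t^{-1}),\qquad\BB^{(d)}=O_{2}(t^{d\lambda}).
\end{gather*}
In $N$ and $\MM$ we estimate $\Grad\bxi$ and $\cc$ in $L^{2}$, and the other factors in $L^{\infty}$. By \eqref{eqn:Close} and the bounds just obtained, every coefficient of $N-N^{H}$ is $O_{2}(t^{-1/4+\lambda+\delta})$, and every coefficient of $\MM-\MM^{H}$ is $O_{2}(t^{-3/4+\lambda+\delta})$. Moreover $N^{H}=O_{2}(t^{-1/4+\lambda})$ and $\MM^{H}=O_{2}(t^{-3/4+\lambda})$. Hence, for any $J\geq1$,
\[
\sum_{d=0}^{J}R^{(d)}=R+N^{H}+O_{2}(t^{-1/4+\lambda+\delta}),\qquad
\sum_{d=0}^{J}\EE^{(d)}=O_{2}(t^{-3/4+\lambda+\delta}).
\]

Let $(\tilde\uu,\tilde p,\tilde\BB)$ be the sum of the coefficients of $(\uu,p,\BB)$ with $d\leq J$. Its errors are the two sums above, together with the terms $\BB^{(d)}\otimes\BB^{(d')}$ and $[\uu^{(d)},\BB^{(d')}]$ for which $d,d'\leq J<d+d'$. These terms are $O_{2}(t^{J\lambda-1})$. Taking $J\lambda\geq\lambda+2$ and using \eqref{eqn:Cancel}, we obtain an approximate solution of order $\lambda+\delta/2$.

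Finally, $\tilde\uu-\uu-\ww$ is a linear combination of the brackets $[\uu^{(d)},\bxi]$. Each of these is $O_{6}(t^{-1/4+\lambda+\delta})$, since $\bxi=O_{6}(t^{3/4+\lambda})$ and $\uu^{(d)}=O_{\infty}(t^{-1/2+\delta})$. With \eqref{eqn:Mollify}, this gives the stated bound.
\end{proof}

\begin{corollary}
\label{cor:Family}
There is a velocity $\bar\uu$ with the following property. For every $a\in\R$ and every $\Lambda>0$ there is an approximate solution of order $\Lambda$ such that
\begin{equation}
\label{eqn:Separate}
\norm{\uu-\bar\uu-a\ww_{*}}_{L^{6}}\lesssim t^{3/4+\delta/4}.
\end{equation}
\end{corollary}

\begin{proof}
Take an approximate solution of order $\lambda'\geq2\delta$, and extend the field $\ff$ in \eqref{eqn:Source} by zero for $t>1$. Then $\ff\in\mathcal{Y}_{\lambda}$ for all $\lambda<\lambda'$. By Lemma~\ref{lem:Fredholm}, we can solve $\ww_{0}-\cT_{0}\ww_{0}=\ff$ in $\mathcal{Y}_{\lambda}$ for some $\lambda\in(\lambda'-\delta/4,\lambda')$. The Cauchy--Schwarz inequality gives $\int_{0}^{t}\norm{\Grad\ww_{0}}\lesssim t^{3/4+\lambda}$, and then \eqref{eqn:Smoothing} gives $\norm{\Grad\ww_{0}}\lesssim t^{-1/4+\lambda}$. Proposition~\ref{prop:Step} therefore raises the order to $\lambda'+\delta/4$, while changing the velocity by at most $Ct^{-1/4+\lambda'-\delta/4}$ in $L^{6}$. Call this an \emph{ordinary step}.

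Starting from Proposition~\ref{prop:First}, finitely many ordinary steps produce an approximate solution of order $2$. Let $\bar\uu$ be its velocity, and let $\ww_{0}$ be the field that the next ordinary step would use, so that $\norm{\Grad\ww_{0}}\lesssim t^{3/2}$. By Proposition~\ref{prop:Mode}, we may instead apply Proposition~\ref{prop:Step} to $\ww_{0}+a\ww_{*}$, with $\lambda=1$. The result has order $1+\delta/2$ and satisfies \eqref{eqn:Separate}. Further ordinary steps preserve \eqref{eqn:Separate}, and finitely many of them reach order $\Lambda$.
\end{proof}

\section{Non-uniqueness and uniqueness of weak solutions}
\label{sec:Exact}

\subsection{Correction to an exact solution}

\begin{proposition}
\label{prop:Exact}
There is a $\Lambda\geq15$, depending only on $\HH$ and $p_{0}$, with the following property. For every approximate solution of order $\Lambda$ there exist $T>0$ and a smooth solution $(\uu+\vv,\BB+\bb)$ of \eqref{eqn:SM} on $(0,T]$, with $\vv(t)\in V$ and
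\[
\norm{\bb(t)}_{H^{2}}+\norm{\Grad\vv(t)}_{H^{2}}\lesssim t^{\Lambda-8}.
\]
\end{proposition}

\begin{proof}
Throughout, $C_{*}$ denotes a constant that depends only on $\HH$ and $p_{0}$. Other constants may depend on the approximate solution. By Definition~\ref{def:Approx}, for $T$ small and $t\leq T$,
\begin{equation}
\label{eqn:Critical}
\begin{gathered}
\norm{\uu}_{L^{\infty}}+\norm{\BB}_{L^{\infty}}\leq C_{*}t^{-1/2},\\
\norm{(\Grad\uu,\Grad\BB,p,R)}_{L^{\infty}}+\norm{(\Grad R,\EE)}_{L^{3}}\leq C_{*}t^{-1}.
\end{gathered}
\end{equation}

The map $\BB\mapsto K(\BB\otimes\BB)\otimes\BB$ is locally Lipschitz on $H^{2}$. So \eqref{eqn:SM} is a semilinear parabolic equation in $H^{2}$, and its solutions exist and are smooth for as long as they remain bounded in that space. For $t_{0}\in(0,T)$, let $(\uu+\vv,p+\pi,\BB+\bb)$ be the solution with $\bb(t_{0})=0$. Then
\begin{equation}
\label{eqn:Difference}
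\begin{gathered}
\vv=K(R+\BB\otimes\bb+\bb\otimes\BB+\bb\otimes\bb),\\
\pd_{t}\bb-\Laplace\bb+[\uu,\bb]+[\vv,\BB+\bb]+\EE=0 .
\end{gathered}
\end{equation}
We work on the largest subinterval of $[t_{0},T]$, starting at $t_{0}$, on which
\begin{equation}
\label{eqn:Bootstrap}
\norm{\bb(t)}_{H^{2}}\leq t^{\Lambda-7}.
\end{equation}
No constant below depends on $t_{0}$. Since $\norm{\BB}_{H^{2}}\lesssim t^{-1}$, we have
\begin{equation}
\label{eqn:v}
\norm{\vv}_{L^{\infty}}+\norm{\Grad\vv}_{H^{2}}\lesssim t^{\Lambda-5/4}+t^{-1}\norm{\bb}_{H^{2}}\lesssim t^{\Lambda-8}.
\end{equation}

Let $\bxi(t)\in V$ solve the linear equation
\[
(\pd_{t}-\Laplace)\bxi=\ww:=\vv-[\uu,\bxi],\qquad\bxi(t_{0})=0,
\]
and put $\cc=\bb-[\BB,\bxi]$ and $q=\pi+\bxi\cdot\Grad p$. Then $(\vv,\pi,\bb)$ is exactly the variation \eqref{eqn:Flow}. By Lemma~\ref{lem:Variation} and \eqref{eqn:DivA}, the equations become
\[
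\Div(R+\cA R+N+\bb\otimes\bb)=0,\qquad\EE+[\EE,\bxi]+\MM+[\vv,\bb]=0 .
\]
Testing the first with $\ww$ and using \eqref{eqn:Critical}, we obtain
\[
\norm{\Grad\ww}\leq C_{*}\big(t^{-1}\norm{\Grad\bxi}+t^{-1/2}\norm{\Grad^{2}\bxi}+t^{-1/2}\norm{\cc}\big)+\norm{R}+\norm{\bb\otimes\bb}.
\]
We insert this in the inequality $\frac12\frac{\rd}{\rd t}\norm{\Grad\bxi}^{2}+\norm{\Grad^{2}\bxi}^{2}\leq\norm{\Grad\ww}\norm{\Grad\bxi}$. Testing the second equation with $\cc$, and writing every bracket as a divergence, gives
\[
\frac{\rd}{\rd t}\norm{\cc}^{2}\leq C_{*}\big(t^{-1}\norm{\cc}^{2}+t^{-2}\norm{\Grad\bxi}^{2}+t\norm{\EE}^{2}+\norm{\vv\otimes\bb}^{2}\big).
\]
By \eqref{eqn:Bootstrap} and \eqref{eqn:v}, $\norm{\bb\otimes\bb}+\norm{\vv\otimes\bb}\lesssim t^{2\Lambda-15}\leq t^{\Lambda}$. Therefore $y=\norm{\Grad\bxi}^{2}+t\norm{\cc}^{2}$ satisfies
\[
y'\leq C_{*}t^{-1}y+Ct^{2\Lambda},\qquad y(t_{0})=0 .
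\]
We choose $\Lambda\geq15$ so that $2\Lambda$ is at least this value of $C_{*}$. Gr\"onwall's inequality then gives $y\lesssim t^{2\Lambda+1}$. Since $\norm{\Grad\BB}_{L^{3}}\lesssim t^{-3/4}$, it follows that
\[
\norm{\bb}^{2}=\norm{\cc+[\BB,\bxi]}^{2}\lesssim t^{-2}y\lesssim t^{2\Lambda-1}.
\]

It remains to recover \eqref{eqn:Bootstrap}. The $H^{2}$ energy estimate for \eqref{eqn:Difference}, with the first inequality in \eqref{eqn:v}, gives
\begin{align*}
\frac{\rd}{\rd t}\norm{\bb}_{H^{2}}^{2}+\norm{\Grad\bb}_{H^{2}}^{2}
&\leq Ct^{-4}\norm{\bb}_{H^{2}}^{2}+Ct^{2\Lambda-5}\\
&\leq\norm{\Grad\bb}_{H^{2}}^{2}+Ct^{-12}\norm{\bb}^{2}+Ct^{2\Lambda-5},
\end{align*}
where we have interpolated $H^{2}$ between $L^{2}$ and $H^{3}$. So $\norm{\bb}_{H^{2}}\leq Ct^{\Lambda-6}\leq\frac12t^{\Lambda-7}$ if $T$ is small. Hence the solution exists and satisfies \eqref{eqn:Bootstrap} on all of $[t_{0},T]$.

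By parabolic smoothing, these solutions are bounded in every $H^{d}$ on compact subintervals of $(0,T]$, uniformly as $t_{0}\to0$. A subsequence converges locally to a smooth solution that satisfies \eqref{eqn:Bootstrap} and \eqref{eqn:v}.
\end{proof}

\subsection{Non-uniqueness for $s<1/2$}

Choose $\delta>0$ with $s<\frac12-30\delta=3\beta-1$. We have $|\Grad^{d}\HH_{0}|\lesssim k^{1+d}$. So the piece of $\HH_{0}$ smoothly localised to a dyadic annulus of radius $r$ has $H^{s}$ norm at most $Ck^{1+s}r^{3/2}=Ck^{1+s-3\beta}$, and these bounds are summable. Thus $\HH_{0}\in H^{s}_{\sigma}$, and its norm tends to zero if we replace $\zeta(r)$ by $\zeta(r/\rho)$ and let $\rho\to0$. The admissible fields $\GG_{0}$ include zero, and by the Peter--Weyl theorem they are dense in $H^{s}_{\sigma}$. The fields $\BB_{0}=\HH_{0}+\GG_{0}$ therefore form a dense set, which contains small compactly supported fields.

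Fix such a $\BB_{0}$. For $a\in\R$, apply Proposition~\ref{prop:Exact} to the approximate solution given by Corollary~\ref{cor:Family}, and call the result $(\uu^{a},\BB^{a})$. The bounds \eqref{eqn:Rates} follow from \eqref{eqn:Close}. By \eqref{eqn:Finite}, $\BB^{a}(t)\to\BB_{0}$ in $L^{2}$ as $t\to0$. The solution is smooth for $t>0$, so it satisfies the energy equality on $[\tau,t]$ for every $\tau>0$. Letting $\tau\to0$ shows that the dissipation is finite and that \eqref{eqn:Energy} holds with equality. So $(\uu^{a},\BB^{a})$ is a Leray--Hopf solution. Finally, \eqref{eqn:Separate} gives
\[
\lim_{t\to0}t^{-3/4}\norm{\uu^{a}(t)-\uu^{a'}(t)}_{L^{6}}=|a-a'|\,\norm{\WW}_{L^{6}}.
\]
For $a\neq a'$ the velocities thus differ at all small positive times, and so do the magnetic fields that determine them.

\subsection{Uniqueness for $s=1/2$}

Here the classical arguments of Fujita and Kato~\cite{FK} and of Serrin~\cite{Serrin} apply. If $\uu=K(\BB_{1}\otimes\BB_{2})$, then
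\[
\norm{[\uu,\BB_{3}]}_{L^{3/2}}\lesssim\norm{\Grad\uu}\,\norm{\Grad\BB_{3}}\lesssim\norm{\BB_{1}}_{H^{3/4}}\norm{\BB_{2}}_{H^{3/4}}\norm{\BB_{3}}_{H^{1}}.
\]
The nonlinearity is thus a bounded trilinear map from $\mathcal{X}=L^{8}(0,T;H^{3/4})\cap L^{4}(0,T;H^{1})$ to $L^{2}(0,T;H^{-1/2})$. The operator $\cD$ maps the latter space into $C([0,T];H^{1/2})\cap L^{2}(0,T;H^{3/2})\subset\mathcal{X}$. For $\BB_{0}\in H^{1/2}_{\sigma}$, the norm of $e^{t\Laplace}\BB_{0}$ in $\mathcal{X}$ tends to zero with $T$. The contraction mapping theorem therefore yields a solution $(\uu,\BB)$ for small $T$. It satisfies the energy equality, and $\Grad\BB,\Grad\uu\in L^{2}(0,T;L^{3})$, since $\norm{\Grad\uu}_{L^{3}}\lesssim\norm{\BB}_{L^{6}}^{2}$.

Let $(\uu+\vv,\BB+\bb)$ be any Leray--Hopf solution with the same initial value. The time derivative of $\BB+\bb$ lies in $L^{2}(0,T;H^{-3/2})$, so each solution may be used as a test function in the equations for the other. Combining the resulting identities with \eqref{eqn:Energy}, we find
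\begin{align*}
\tfrac12\norm{\bb(t)}^{2}&+\int_{0}^{t}\big(\norm{\Grad\bb}^{2}+\norm{\Grad\vv}^{2}\big)\\
&\leq\int_{0}^{t}\!\!\int(\bb\cdot\Grad)\uu\cdot\bb+(\bb\cdot\Grad)\BB\cdot\vv-(\vv\cdot\Grad)\BB\cdot\bb\\
&\leq C\int_{0}^{t}\big(\norm{\Grad\uu}_{L^{3}}\norm{\Grad\bb}+\norm{\Grad\BB}_{L^{3}}\norm{\Grad\vv}\big)\norm{\bb}.
\end{align*}
The inequalities of Young and Gr\"onwall give $\bb=\vv=0$. Theorem~\ref{thm:Main} is now proved.

\section{Smooth initial data}

Together with \cite{MRR}, Theorem~\ref{thm:Main} decides whether finite energy suffices for uniqueness in \eqref{eqn:SM}: it does in the plane, and it does not in space. It says nothing about whether smooth solutions in three dimensions can become singular, and our method does not reach that question. The instability needs shells at arbitrarily small scales, which resistivity removes at any positive time. The mechanism is also absent when $\eta=0$, so we make no claim about the non-resistive problem raised at the end of \cite{MRR}.

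\end{document}
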